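\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem*{ThNoNum}{Theorem}
\newtheorem{CorOwnNum}{Corollary}
\newtheorem{ThNum}{Theorem}[subsection]
\newtheorem{LemNum}[ThNum]{Lemma}
\newtheorem{PropNum}[ThNum]{Proposition}
\theoremstyle{definition}
\newtheorem*{DefNoNum}{Definition}
\newtheorem*{RemNoNum}{Remark}
\numberwithin{equation}{section}

\newcommand{\hyp}{\mathbf H}
\newcommand{\integer}{\mathbf Z}
\newcommand{\rational}{\mathbf Q}
\newcommand{\real}{\mathbf R}
\newcommand{\complex}{\mathbf C}
\newcommand{\ball}{\operatorname{B}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\volume}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sk}{\operatorname{sk}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}

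\begin{document}

\title[Global Rigidity beyond Cone Angle $\pi$]
{Global Rigidity of Hyperbolic 3-Cone-Manifolds beyond Cone Angle $\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact orientable hyperbolic 3-cone-manifold, singular along a link with cone angles between $\pi$ and $4\pi/3$, is determined by its topological type and its cone angles. For a knot, global rigidity therefore holds at every angle up to $4\pi/3$. Above $\pi$, the singular set may run into itself as the angles decrease. We continue the deformation through such collisions, uniquely and reversibly, by letting two strands hook onto each other.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $C$ be a compact orientable hyperbolic 3-cone-manifold without boundary, whose singular set $\varSigma$ is a nonempty link. Hodgson and Kerckhoff \cite{HK} proved that the cone angles are local coordinates for the deformations of $C$ as long as they are $\leq 2\pi$. The global rigidity problem asks for the counterpart of Mostow's theorem: do the topological type of $(C,\varSigma)$ and the cone angles determine $C$?

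Kojima \cite{Kojima} proved that they do when all angles are $\leq\pi$, by decreasing the angles until the complete structure on $C-\varSigma$ is reached. He expected the bound to be unnecessary. Weiss \cite{Weiss07} extended the theorem to singular graphs under the same bound. Global rigidity is still expected up to $2\pi$ (see \cite[\S2.2]{MWYY}), but to our knowledge it has not been established for general links at any angle strictly between $\pi$ and $2\pi$.

The bound $\pi$ marks a real change in the geometry. Beyond it, two strands of $\varSigma$ can collide. Fujii \cite{Fujii} proved convergence of deformations under an assumption which rules this out. Yoshida \cite{Yoshida} then showed, in a cusped example, that collisions do happen while the angles decrease. In one of his families the colliding strands have angle $2\arccos(1-\sqrt2)\approx 1.27\pi$. So one cannot expect to reach the complete structure through cone-manifolds of the original type. Our main theorem says that rigidity survives.

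\begin{ThNoNum}
Let $C$ be a compact orientable hyperbolic 3-cone-manifold whose singular set $\varSigma$ is a link with cone angles $\alpha^1,\dots,\alpha^n$. Assume that
\begin{equation}\label{Angles}
\alpha^j\leq 4\pi/3\ \text{ for all } j,\qquad
\alpha^i+\alpha^j\leq 2\pi\ \text{ whenever } \alpha^i<\pi .
\end{equation}
Then every homeomorphism $(C,\varSigma)\to(C',\varSigma')$ onto a hyperbolic cone-manifold which preserves the cone angles is isotopic to an isometry.
\end{ThNoNum}

Nothing is assumed about the topology of $C$ or the geometry of $\varSigma$. The condition \eqref{Angles} holds when all angles are $\leq\pi$. That case is Kojima's theorem, and it is used in the proof. The principal new cases are the following.

\begin{CorOwnNum}\label{Knots}
Global rigidity holds if all the cone angles lie in $[\pi,4\pi/3]$. It also holds if they are all equal and at most $4\pi/3$, and in particular for every knot with cone angle at most $4\pi/3$.
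\end{CorOwnNum}

The proof also compares structures with different angles, whether or not they are joined by a deformation of constant topological type.

\begin{CorOwnNum}\label{Volumes}
Let $(C,\varSigma)$ and $(C',\varSigma')$ be homeomorphic compact orientable hyperbolic 3-cone-manifolds, singular along links. If all the cone angles of $C$ equal $\alpha$, all those of $C'$ equal $\alpha'$, and $\alpha<\alpha'\leq4\pi/3$, then $\volume C>\volume C'$.
\end{CorOwnNum}

The idea is to treat the strands as ropes under tension. When two of them meet they do not cross. They hook onto each other at a vertex of valence four, and they may come apart again later. The vertex remembers how to separate them, by means of a curve in its link. We call such objects {\it clasped cone-manifolds}.

Three facts make this work. First, the condition that two strands press against each other turns out to be the $\CAT(1)$ condition for a branched cover of the link. Second, the gap between two strands is a monotone function of the pressure between them, so the deformation passes every collision uniquely, in both directions. Third, all the clasped cone-manifolds which occur are quotients of $\CAT(-1)$ spaces by one hyperbolic group, and this gives compactness. Together they carry $C$ down to angles $\leq\pi$ (Theorem~\ref{Deformation}) and carry Kojima's isometry back up.

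We do not reach $2\pi$. Above $4\pi/3$ three strands can meet at a point, and our analysis of vertices does not apply. The second condition in \eqref{Angles} excludes collisions which involve a strand of angle $<\pi$. Along such a strand the double branched cover is not negatively curved.

The plan of decreasing the angles and returning by local rigidity is Kojima's. Local rigidity in the presence of vertices is due to Mazzeo and Montcouquiol \cite{MM} and to Weiss \cite{Weiss13}. Our Lemma~\ref{Positive} adds a sign to Weiss's vanishing theorem, and twist coordinates on links were used by Montcouquiol and Weiss \cite{MW}. Upper curvature bounds for branched covers of positively curved polyhedra are studied by Panov and Petrunin \cite{PP}. Section~4 combines Gromov's count of critical scales \cite{Gromov} with the Gauss-Bonnet formula on level sets, in the spirit of Petrunin \cite{Petrunin}. The diameter bound uses the method of Bestvina \cite{Bestvina} and Paulin \cite{Paulin}.

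The first section treats a single vertex. In the second, we define clasped cone-manifolds and deform them locally. The third section introduces the $\CAT(-1)$ covers. We prove a Margulis lemma for them in section 4, and compactness in section 5. The last section assembles the proofs.

\section{Vertices of Valence Four}

In this section, we decide when a branched cover of the link of a vertex is $\CAT(1)$, and describe the borderline case. For $\CAT(\kappa)$ spaces we refer to \cite{BH}.

\subsection{Links and Slopes}

Let $S$ be a 2-sphere with a spherical cone metric having four cone points: $P_\pm$ of angle $\alpha$ and $Q_\pm$ of angle $\beta$, where $\pi<\alpha,\beta<4\pi/3$. Let $S^\circ$ be its nonsingular part. By Gauss-Bonnet,
\begin{equation}\label{LinkArea}
\area S=2(\alpha+\beta-2\pi)<\min\{\alpha,\beta\}.
\end{equation}
A {\it slope} $s$ is an isotopy class of simple closed curves in $S^\circ$ separating $P_\pm$ from $Q_\pm$. When $\alpha=\beta$, the division of the four points into pairs is part of the choice of $s$.

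The double cover of $S$ branched over the cone points is conformally a torus $\complex/\mathcal L$, and $s$ corresponds to a primitive vector $\varsigma\in\mathcal L$. Let
\[
Z=Z(S,s)=\complex/\integer\varsigma ,
\]
with the metric pulled back from $S$. The cone angles of this cylinder are $2\alpha$ and $2\beta$, so it is locally $\CAT(1)$. The deck group of $Z\to S$ is the infinite dihedral group $D_\infty$. Each involution in it exchanges the ends of $Z$ and fixes exactly two points.

The map $\tau(p)=p+\varsigma/2$ is a free involution of $Z$. It preserves the ends, commutes with $D_\infty$, and exchanges the two fixed points of each involution. It induces a conformal involution of $S$ preserving the cone angles. A spherical metric on the sphere with at least three cone points, all of angle $<2\pi$, is determined by its conformal class and its angles \cite{LT}. Hence $\tau$ is an isometry. We set
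\[
\ell(S,s)=\min_{p\in Z}d(p,\tau p).
\]

If a path $\sigma$ realizes this minimum, then every half of the closed curve $\sigma\cup\tau\sigma$ does too. So this curve is an isometrically embedded circle. It is essential in $Z$, because $\tau$ has no fixed point. It contains a cone point, since otherwise a nearby equidistant curve would be shorter.

Thus $\ell$ is the least distance between the two fixed points of an involution. In particular, a $K$-bilipschitz change of $S$ changes $\ell(S,s)$ by a factor at most $K$, for all $s$ at once. Also $\ell(S,s)\to\infty$ as $s$ leaves every finite set, because $2\ell$ is the length of a closed curve in the class $\varsigma$ on the torus.

\begin{LemNum}\label{CATone}
$Z$ is $\CAT(1)$ if and only if $\ell(S,s)\geq\pi$.
\end{LemNum}

\begin{proof}
If $Z$ is $\CAT(1)$ and $d(p,\tau p)<\pi$, then $\tau$ fixes the midpoint of $p$ and $\tau p$. This is impossible.

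Suppose that $Z$ is not $\CAT(1)$. We use \cite[II.4.16]{BH} and its proof: there is $r<\pi$ such that points at distance $<r$ are joined by a unique geodesic, some pair at distance $r$ is joined by two, and any two such geodesics form an isometrically embedded circle $O$ of length $2r$. If one such $O$ is essential, it meets $\tau O$, since $\tau$ has finite order and preserves the ends. Then $O$ contains a pair $p,\tau p$, and $\ell\leq r<\pi$.

It remains to show that no such $O$ bounds a disk. Otherwise choose such a disk $D$ of least area, and let $g\in D_\infty$ satisfy $gD\neq D$. By uniqueness of geodesics, $O\cap gO$ is empty, connected, or a pair of antipodal points. Suppose that $gO$ enters the interior of $D$. In the first two cases $gD\subset D$, which is absurd. In the last, a half of $gO$ cuts off a smaller disk of the same kind.

So distinct translates of $D$ have disjoint interiors. The stabilizer of $D$ has order 1 or 2. In the first case Gauss-Bonnet gives $\area S\geq\area D\geq2\pi$. In the second, $D$ has an interior cone point, of angle $2\alpha$ say, and $2\area S\geq\area D\geq2\alpha$. Both contradict \eqref{LinkArea}.
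\end{proof}

\subsection{Crossings}

Fix an oriented line $L\subset\hyp^3$, thought of as vertical, and a point $o\in L$. Take two lines orthogonal to $L$, at heights $d/2$ and $-d/2$ where $d\geq0$, twisted by an angle $\varphi$. Remove the wedge of angle $2\pi-\alpha$ which has the upper line as its edge and is bisected by the upper part of $L$. Likewise remove a wedge of angle $2\pi-\beta$ below the lower line. Glue the two faces of each wedge by a rotation about its edge. We denote the result by
\[
H(\alpha,\beta,\varphi,d).
\]
This makes sense also when $\alpha$ or $\beta$ equals $\pi$.

For $d>0$, the singular set consists of two lines, separated by the horizontal plane through $o$. For $d=0$, $0<\varphi<\pi$ and $\alpha,\beta>\pi$, the space is the cone over a link $W(\alpha,\beta,\varphi)$. This link consists of a lune of angle $\alpha-\pi$ with corners $P_\pm$ and a lune of angle $\beta-\pi$ with corners $Q_\pm$. They are glued along a circle of length $2\pi$, the {\it equator}. We always give $W$ the slope of the equator, pushed off the cone points so that each lune keeps its corners.

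\begin{LemNum}\label{Wall}
$\ell(S,s)=\pi$ if and only if $(S,s)$ is some $W(\alpha,\beta,\varphi)$. The equator is then determined by $(S,s)$.
\end{LemNum}

\begin{proof}
For $W$, the cylinder $Z$ is a chain of pieces. Each is the spherical suspension of two disjoint intervals, and consecutive pieces are glued along $\pi$-convex circles. By Reshetnyak's gluing theorem $Z$ is $\CAT(1)$, and so $\ell=\pi$. The equator is the image of the four geodesics which join the fixed points of one involution to those of another, where the two involutions generate $D_\infty$. These geodesics have length $<\pi$, so they are unique.

Conversely let $\ell=\pi$, so that $Z$ is $\CAT(1)$. Let $\sigma$ be a path of length $\pi$ from a cone point $P$ to $\tau P$, and let $O=\sigma\cup\tau\sigma$. Say $P$ has angle $2\alpha$, and let $m$ be the involution fixing it. The two angles of $O$ at $P$ are $\alpha\pm\gamma$, with $0\leq\gamma\leq\alpha-\pi$. Choose $\sigma$ so that $\gamma$ is maximal.

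The geodesics $\sigma$ and $m\tau\sigma$ have the same ends and make the angle $\gamma$. In a $\CAT(1)$ space, two shortest paths of length $\pi$ with common ends and angle $<\pi$ span a spherical lune \cite[Lemma 2.5]{BB}. Hence the region $R$ between $O$ and $mO$ consists of two lunes of angle $\gamma$, exchanged by $m$. It lies on the side of $O$ where the angle at $P$ is $\alpha+\gamma$. If $\gamma=0$, then $mO=O$.

The interior of $\sigma$ contains a cone point $Q$. Otherwise all geodesics leaving $P$ near $\sigma$ would reach $\tau P$ at time $\pi$, and $\gamma$ could be increased. Let $m'\neq m$ be the involution fixing $Q$. As before, the region $R'$ between $O$ and $m'O$ consists of two lunes with corners $Q,\tau Q$, of some angle $\gamma'\geq0$.

The angles $\gamma,\gamma'$ are not both zero, since the infinite group $\langle m,m'\rangle$ cannot preserve $O$. If both are positive, then $R$ and $R'$ lie on opposite sides of $O$: the angle of $O$ at $Q$ is $\pi$ on the side of $R$, and is $>\pi$ on the side of $R'$. In every case, then, the translates of the nondegenerate lunes under $\langle m,m'\rangle$ tile $Z$. Each cone point must be a corner of a tile. It follows that $\langle m,m'\rangle=D_\infty$, that $\gamma,\gamma'>0$, and that $S$ is the union of the lunes $R/m$ and $R'/m'$. The cone angles force $\gamma=\alpha-\pi$ and $\gamma'=\beta-\pi$.
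\end{proof}

\subsection{Deformations of a Crossing}\label{Coordinates}

Fix $W_0=W(\alpha_0,\beta_0,\varphi_0)$. The group $\pi_1(W_0^\circ)$ has index two in the orbifold group of the quotient of $W_0^\circ$ by the half turn about $L$. The latter is generated by meridians $\mu_P,\mu_Q$ and a half $r$ of the equator, with relations $(\mu_Pr^{-1})^2=(\mu_Qr)^2=1$. For $(\alpha,\beta)$ near $(\alpha_0,\beta_0)$ and complex $(z,w)$ near $(0,i\varphi_0)$, we define a representation $\rho_{z,w}$ of it.

Send $r$ to the screw motion along $L$ of complex length $\pi i+z/2$. If $z=ic$ with $c$ real, send $\mu_P,\mu_Q$ to the rotations by $\alpha,\beta$ about two rays from $o$. The rays lie in a fixed vertical half plane, and their latitudes satisfy
\[
\sin\eta_P=\cot\frac\alpha2\,\tan\frac c4,\qquad
\sin\eta_Q=-\cot\frac\beta2\,\tan\frac c4 .
\]
These equations say that $\mu_Pr^{-1}$ and $\mu_Qr$ have trace zero. For general $z$, continue the matrices analytically. Finally conjugate the image of $\mu_P$ by the screw motion along $L$ of complex length $w$.

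We restrict $\rho_{z,w}$ to $\pi_1(W_0^\circ)$. Then $\rho_{0,d+i\varphi}$ is the holonomy of $H(\alpha,\beta,\varphi,d)$ for $d\geq0$. On the other hand $\rho_{ic,i\varphi}$ fixes $o$. So it is the holonomy of a unique spherical cone metric near $W_0$, which we call $S(\alpha,\beta,\varphi,c)$.

\begin{LemNum}\label{Sign}
For $S=S(\alpha,\beta,\varphi,c)$ close enough to $W_0$, the number $\ell(S,s)-\pi$ has the sign of $c$.
\end{LemNum}

\begin{proof}
Let $\sigma$ realize $\ell$. By symmetry we may assume that it joins a lift $P$ of $P_+$ to $\tau P$. It is close to a geodesic of length $\pi$ from $P$ to $\tau P$ in $Z(W_0,s)$. Every such geodesic is a meridian of one of the two lunes with corner $P$. Indeed, any other one would span a further lune with a side of one of these, and the cone point on that side would have angle $2\pi$.

Let $Q$ be the cone point on the side of this lune nearest to the meridian. Put $x=d(P,Q)$ and $y=d(Q,\tau P)$. The developed positions of $P,Q,\tau P$ have latitudes $O(c)$, and their longitudes advance by $\pi+c/2$ in total. Hence
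\[
x+y=\pi+c/2+O(c^2).
\]
If $\sigma$ passes through $Q$, then $\ell=x+y$. Otherwise $\sigma$ is a smooth geodesic. It passes $Q$ on the side of the lune, since the angle on the other side is near $2\beta_0-\pi>\pi$. Develop the triangle $P,Q,\tau P$ into the unit sphere. If $u$ is the distance from $Q$ to the midpoint of $\sigma$, then
\[
\cos x+\cos y=2\cos(\ell/2)\cos u .
\]
Here $u<\pi/2$, because the lune has angle $<\pi/2$. So $\ell-\pi$ has the sign of $x+y-\pi$.
\end{proof}

One may think of $d$ as the gap between the strands, and of $c$ as the pressure between them.

\section{Clasped Cone-Manifolds}

In this section, we introduce the class of spaces in which the deformation takes place, and show that it can be continued locally in exactly one way.

\subsection{Preliminaries}\label{Definitions}

Given an angle set $(\alpha^1,\dots,\alpha^n)$, call an index $j$ {\it wide} if $\pi<\alpha^j<4\pi/3$, and {\it narrow} if $\alpha^j+\alpha^i<2\pi$ for all $i$. The angle set is {\it strict} if every index is wide or narrow, and at least one is wide. We fix a strict angle set and put, for $0\leq t\leq1$,
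\[
\alpha^j(t)=
\begin{cases}
(1-t)\alpha^j+t\pi&\text{if $j$ is wide},\\
\alpha^j&\text{if $j$ is narrow}.
\end{cases}
\]

\begin{DefNoNum}
A {\it clasped cone-manifold} at time $t$ is a closed connected oriented hyperbolic 3-cone-manifold $C$ with the following data.
\begin{enumerate}
\item Each singular edge, possibly a circle, has a label $j$, and its cone angle is $\alpha^j(t)$.
\item Each vertex $v$ has valence four, and its link $S_v$ has a slope $s_v$. Two edges on the same side of $s_v$ have the same wide label, and $\ell(S_v,s_v)\geq\pi$.
\end{enumerate}
A vertex is a {\it crossing} if $\ell(S_v,s_v)=\pi$, and is {\it tight} otherwise. The {\it resolution} of $C$ is the 3-manifold with a labelled link obtained as follows: replace a small ball about each $v$ by the trivial two string tangle in which $s_v$ bounds a disk separating the strings.
\end{DefNoNum}

At time $1$ there are no vertices, since their links would have zero area. Let $N$ be the nonsingular part of $C$. The group of the link complement in the resolution is $\Pi(C)=\pi_1(N)/\langle\!\langle s_v\rangle\!\rangle$.

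We say that $C_k$ {\it converges} to $C$ if the following holds. A small ball about each vertex $v$ of $C$ is the limit of balls in $C_k$. These are either balls about vertices whose links tend to $S_v$, or central balls in spaces $H(\alpha_k,\beta_k,\varphi_k,d_k)$ with $0<d_k\to0$. Outside smaller concentric balls there are $(1+o(1))$-bilipschitz homeomorphisms between $C$ and $C_k$, which preserve the labelled singular sets and tend to the identity of the models on the overlaps.

The convergence {\it respects slopes} if, for large $k$, each $s_v$ corresponds to the slope of the vertex or to the equator of the model in $C_k$. A {\it continuous family} is one which is continuous for slope respecting convergence. The resolutions of its members are homeomorphic, and the groups $\Pi(C_t)$ are identified up to conjugation.

We will use the holonomy principle in the following form. Let $\rho'$ be a representation of $\pi_1(N)$ near the holonomy of $C$, sending meridians to rotations by the angles $\alpha^j(t')$. Suppose that its restriction to each $\pi_1(S_v^\circ)$ is the holonomy of a cone, or of a space $H(\alpha,\beta,\varphi,d)$, near the cone over $S_v$. Then $\rho'$ is the holonomy of a cone-manifold near $C$ containing these models, and this cone-manifold is unique up to an isometry near the identity. One deforms the exterior of the singular set by the Ehresmann-Thurston theorem \cite[I.1.7]{CEG} and glues back the tubes and the model balls, as in \cite{Weiss13,MW}.

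\subsection{Positivity}

Let $\mathcal E$ be the flat bundle of germs of Killing fields on $N$. At a point, a Killing field is the sum of a translation along a vector $u$ and a right handed rotation about a vector $u'$. Writing it as $u+iu'$ identifies $\mathcal E$ with $TN\otimes\complex$. The flat connection becomes
\[
D_Xf=\nabla_Xf-iX\times f .
\]

Let $\mathcal K\subset H^1(N;\mathcal E)$ be the space of classes vanishing on every meridian. Near a vertex $v$, the holonomy preserves the splitting into translations and rotations at $v$. So $\xi\in\mathcal K$ restricts to $b_v+ia_v$, where $b_v,a_v\in H^1(S_v^\circ;\real^3)$ have compactly supported representatives. Orient $S_v$ as the boundary of the ball about $v$, and set
\[
\Phi(\xi)=-\sum_v\int_{S_v}\langle b_v\wedge a_v\rangle .
\]

\begin{LemNum}\label{Positive}
$\Phi(\xi)>0$ for every nonzero $\xi\in\mathcal K$.
\end{LemNum}

\begin{pf*}
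\end{pf*}

\begin{proof}
Represent $\xi$ by a closed form $\omega=b+ia$ of the following kind. Near each vertex, it is the radial pullback of a compactly supported form on $S_v^\circ$. Near each edge, it is $h(\zeta)\,d\zeta$ times the translation along the edge, where $\zeta$ is the length coordinate and $h$ is a complex function. This is possible because $\xi$ vanishes on meridians, and the Killing fields invariant under a meridian are the complex multiples of that translation. The form $\omega$ is $O(1/r)$ at distance $r$ from a vertex and is bounded elsewhere, so it is in $L^2$.

Regard $a,b$ as endomorphisms of $TN$. The equation $D\omega=0$ reads
\begin{align*}
d^\nabla a(X,Y)&=X\times b(Y)-Y\times b(X),\\
d^\nabla b(X,Y)&=-X\times a(Y)+Y\times a(X).
\end{align*}
If $\sigma_2$ denotes the sum of the principal $2\times2$ minors, it follows that
\begin{equation}\label{Stokes}
d\langle b\wedge a\rangle=-2\bigl(\sigma_2(a)+\sigma_2(b)\bigr)\,d\volume .
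\end{equation}
Let $I(\omega)$ be the integral of the right hand side over $N$. It is continuous in $L^2$. Since $\langle b\wedge a\rangle$ vanishes near the edges, Stokes's theorem gives $I(\omega)=\Phi(\xi)$. It also gives $I(\omega-Df)=I(\omega)$ for compactly supported $f$. The same then holds for all $f$ in the closure $H^1_0$ of such sections in the Sobolev space $H^1$.

Consider the Hodge-Dirac operator on pairs of a function and a vector field,
\[
\mathcal D(u,f)=(-\dv f,\ \nabla u+\curl f).
\]
Since all cone angles are $<2\pi$, it is essentially self-adjoint on compactly supported sections. This is the one analytic fact we quote; see \cite[\S4]{Weiss05} and, for links with angles $<2\pi$, \cite[\S2]{Weiss13}. The Weitzenb\"ock formula $\|\mathcal D(u,f)\|^2=\|\nabla u\|^2+\|\nabla f\|^2-2\|f\|^2$ shows that the domain of the closure is $H^1_0$. Hence $\mathcal D+2i$ maps $H^1_0$ onto $L^2$.

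For an orthonormal frame $(e_k)$, write $\tr\omega=\sum\langle\omega(e_k),e_k\rangle$ and $\sk\omega=\sum e_k\times\omega(e_k)$. Then
\[
\tr Df=\dv f,\qquad \sk Df=\curl f+2if .
\]
So $\dv\sk\omega'=2i\tr\omega'$ for every closed form $\omega'$. Solve
\[
(\mathcal D+2i)(u,f)=(-\tr\omega,\ \sk\omega)
\]
in $H^1_0$. The solution is smooth on $N$. The form $\omega'=\omega-Df$ has $\tr\omega'=-2iu$ and $\sk\omega'=\nabla u$. Thus $\dv\nabla u=4u$, and $u=0$ because $u\in H^1_0$.

So $\omega'$ is symmetric and traceless. For such an endomorphism $-2\sigma_2$ is the square of the norm. Therefore $\Phi(\xi)=I(\omega')=\|\omega'\|^2$, which vanishes only if $\xi=0$.
\end{proof}

We compute the term of $\Phi$ at a crossing. Let $\xi_z,\xi_w\in H^1(S_v^\circ;\mathcal E)$ be the partial derivatives of $\rho_{z,w}$. Both are real classes, since $\rho_{z,w}$ fixes $o$ for imaginary $z,w$. On an annulus about $s_v$ the holonomy is trivial, and the unit translation $\nu$ along $L$ is a parallel section. The class $\xi_w$ is represented by $d\chi\otimes\nu$, where $\chi$ rises across the annulus from $0$ on the side of $Q_\pm$ to $1$ on the side of $P_\pm$. On the annulus, $\xi_z$ is represented by $d\theta\otimes\nu/2\pi$, where $\theta$ is the longitude about $L$. Hence $\int\langle\xi_z\wedge\xi_w\rangle=1$.

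The pairing is skew, so $\xi_z,\xi_w$ are independent. The holonomy of a link is irreducible \cite{MW}, so the nearby characters of $\pi_1(S_v^\circ)$ with given meridian angles form a complex surface. Thus $(z,w)$ are coordinates on it. A tangent vector $(\dot z,\dot w)$ contributes to $\Phi$ the amount
\begin{equation}\label{Pairing}
\operatorname{Im}\dot z\,\operatorname{Re}\dot w-\operatorname{Re}\dot z\,\operatorname{Im}\dot w .
\end{equation}

\subsection{Local Deformations}

\begin{PropNum}\label{Local}
Let $C$ be a clasped cone-manifold at time $t_0$. There is a continuous family $\{C_t\}$, defined on a neighborhood of $t_0$ in $[0,1]$, with $C_{t_0}=C$ and the following properties.
\begin{enumerate}
\item Suppose that clasped cone-manifolds $C^k$ at times $t_k$ converge to $C$, respecting slopes. Then for large $k$ there is an isometry $C^k\to C_{t_k}$ which is near the identity and preserves labels and slopes.
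\item $\volume C_t$ is strictly increasing.
\end{enumerate}
\end{PropNum}

\begin{proof}
Without vertices, this is the theorem of Hodgson and Kerckhoff together with Schl\"afli's formula. So suppose that $C$ has $V>0$ vertices, hence $2V$ edges with ends, and $V'$ singular circles.

The holonomy is irreducible, and it lifts to $\SL_2(\complex)$ because $N$ is parallelizable. The exterior of the singular set has Euler characteristic $-V$ and has $V'$ boundary tori, each with nontrivial holonomy. By Thurston's estimate \cite[Proposition 3.2.1]{CS}, the character variety has dimension at least $3V+V'$ at the holonomy.

By Lemma~\ref{Positive}, the map $\xi\mapsto(b_v)_v$ is injective on $\mathcal K$. Each $b_v$ lies in a real plane, so $\dim_\complex\mathcal K\leq V$. There are $2V+V'$ meridians, and therefore $\dim_\complex H^1(N;\mathcal E)\leq3V+V'$. Equality must hold throughout. Hence the variety is smooth, and the meridian traces have independent differentials. The characters with meridian angles $\alpha^j(t)$ thus form a complex manifold $\mathcal X_t$ of dimension $V$. It depends analytically on $t$, and its tangent space at the holonomy is $\mathcal K$.

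At a crossing $v$ we have the functions $z_v,w_v$ on $\mathcal X_t$. At a tight vertex, the $\SU(2)$ characters of $\pi_1(S_v^\circ)$ form a real surface in the complex one. Let $y_v$ be an $\real^2$-valued analytic defining function for it, so that $\dot y_v=0$ means $b_v=0$. If all $\dot z_v$ and all $\dot y_v$ vanish, then $\Phi=0$ by \eqref{Pairing}. By Lemma~\ref{Positive}, the $z_v$ and $y_v$ are therefore real analytic coordinates on $\mathcal X_t$.

Set $y_v=0$ at the tight vertices, and $z_v=ic_v$ with $c_v$ real at the crossings. Put $d_v=\operatorname{Re}w_v$. This defines an analytic map $d(t,c)$ with $d(t_0,0)=0$. By \eqref{Pairing} and Lemma~\ref{Positive},
\begin{equation}\label{Monotone}
\Bigl\langle\frac{\partial d}{\partial c}(t_0,0)\,\dot c,\ \dot c\Bigr\rangle>0\qquad\text{for }\dot c\neq0 .
\end{equation}
Consider the conditions
\begin{equation}\label{Complementary}
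c_v\geq0,\qquad d_v\geq0,\qquad c_vd_v=0\qquad\text{at every crossing }v .
\end{equation}
For any $\epsilon>0$, their solutions are the fixed points of the map $c\mapsto(c-\epsilon\,d(t,c))_+$, where the positive part is taken in each coordinate. Fix a small $\epsilon$. By \eqref{Monotone}, this map is a uniform contraction of a small ball about $0$, for $t$ near $t_0$. So \eqref{Complementary} has a unique small solution $c(t)$, and it is continuous in $t$.

The holonomy principle turns this solution into a cone-manifold $C_t$. A tight vertex remains a tight vertex. If $d_v=0$, a crossing becomes the cone over $S(\alpha,\beta,\varphi,c_v)$, and $\ell\geq\pi$ by Lemma~\ref{Sign}. If $d_v>0$, then $c_v=0$ and the crossing becomes a ball in $H(\alpha,\beta,\varphi,d_v)$.

Now let $C^k$ be as in (1). By Lemma~\ref{Wall}, a tight vertex of $C$ can only be a limit of vertices, so $y_v=0$ for $C^k$. Near a crossing there are two possibilities. If $C^k$ has a vertex there, then $z_v$ is imaginary and $d_v=0$, and $c_v\geq0$ by Lemma~\ref{Sign}. If it has two separate strands, then $z_v=0$. In that case $d_v$ is the distance between the strands, because the equator of the limit is unique. So the character of $C^k$ satisfies \eqref{Complementary}, and (1) follows.

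Finally, choose at each crossing one of the equations $c_v=0$, $d_v=0$. By \eqref{Monotone}, every such choice has a unique small solution, analytic in $t$. The signs of analytic functions are constant on short intervals on either side of $t_0$. On each of these intervals, $\{C_t\}$ is therefore an analytic family of constant topological type. Schl\"afli's formula \cite{CHK} gives (2), since the wide angles decrease and the others are fixed.
\end{proof}

\begin{RemNoNum}
The slopes at tight vertices play no part in the construction of the metrics $C_t$. To obtain the isometry in (1), it is enough that the tight vertices are limits of vertices and that the slopes are respected at the crossings.
\end{RemNoNum}

\section{Branched Covers}

In this section and the next two, we fix a cone-manifold $C_0$ without vertices at time $0$, of topological type $(M,\varSigma)$. Let $\mathcal C$ be the set of clasped cone-manifolds, at all times, whose resolution is homeomorphic to $(M,\varSigma)$ with its labels and whose volume is at least $\volume C_0$. Finite groups count as virtually cyclic.

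\subsection{Negative Curvature}

Put $n_j=2$ if $j$ is wide. If $j$ is narrow, choose an integer $n_j\geq3$ with $n_j\alpha^j\geq2\pi$. Let $\Gamma$ be the fundamental group of the orbifold with underlying space $M$ and order $n_j$ along the $j$th component of $\varSigma$.

Let $C\in\mathcal C$. Attach the group $\integer/n_j$ to its edges of label $j$, and the deck group of $Z(S_v,s_v)$ to each vertex $v$. The latter is the orbifold group of the tangle which replaces $v$. So we obtain a complex of groups with fundamental group $\Gamma$. Its local developments have $\CAT(1)$ links, by Lemma~\ref{CATone} and the inequality $n_j\alpha^j(t)\geq2\pi$. By \cite[III.$\mathcal C$.4.17]{BH},
\[
C=Y/\Gamma,
\]
where $Y=Y(C)$ is a piecewise hyperbolic $\CAT(-1)$ complex with finitely many shapes, and the stabilizers are the groups we attached. The space $Y$ is not locally compact at its vertices.

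Each element of $\Gamma$ has a fixed point or an axis in $Y$ \cite{Bridson}. Hence a virtually cyclic subgroup preserves a point or a line. A finite subgroup fixes a point, and so is cyclic. Its nontrivial elements all have the same fixed set, a complete singular geodesic.

By the {\it group} of a connected subset of $C$ we mean the stabilizer of a component of its preimage in $Y$.

\begin{LemNum}\label{NoSplitting}
$\Gamma$ is word hyperbolic, and has no nontrivial splitting over a virtually cyclic subgroup.
\end{LemNum}

\begin{proof}
$\Gamma$ acts properly and cocompactly on $Y(C_0)$, which is $\CAT(-1)$ and is an oriented contractible 3-manifold. So $\Gamma$ is hyperbolic, $H_3(\Gamma;\rational)=\rational$, and rational $H_3$ vanishes for subgroups of infinite index. Rational $H_2$ vanishes for virtually cyclic groups. A splitting would contradict the Mayer-Vietoris sequence.
\end{proof}

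\begin{LemNum}\label{Isoperimetric}
Let $R\subset C$ be a connected domain with piecewise smooth boundary whose group is virtually cyclic. Then $2\volume R\leq\area\partial R$.
\end{LemNum}

\begin{proof}
If $f$ is the distance from a point of $Y$, then $(\cosh f)''\geq\cosh f$ along geodesics. So $\Delta f\geq2$ weakly on the nonsingular part. By a limit, the same holds for Busemann functions.

If the group fixes a point, let $f$ be the distance from it. If it preserves a line, let $f$ be the mean of the Busemann functions of the two ends. In both cases $f$ descends to $R$, with $|\nabla f|\leq1$ and $\Delta f\geq2$. Now apply the divergence theorem. The singular set has codimension two and does not contribute.
\end{proof}

\subsection{Spheres and Tori}

For a surface $F\subset M$ transverse to $\varSigma$, let $\delta(F)$ be the sum of the {\it initial} defects $2\pi-\alpha^j$ over the points of $F\cap\varSigma$. Each term lies strictly between $2\pi/3$ and $2\pi$.

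\begin{LemNum}\label{Spheres}
Let $F\subset M$ be an embedded torus disjoint from $\varSigma$, or an embedded sphere with $\delta(F)\leq4\pi$. Then $F$ separates $M$, and the group of one side is virtually cyclic.
\end{LemNum}

\begin{proof}
Suppose first that the orbifold Euler characteristic of $F$ is $\geq0$. The group of $F$ is then virtually abelian, and so virtually cyclic. Apply Lemma~\ref{NoSplitting} to the action of $\Gamma$ on the tree dual to the preimage of $F$. This gives both assertions.

A separating sphere meets each component of $\varSigma$ an even number of times. If $\delta(F)\leq4\pi$, it has at most four cone points. If it has four, with labels $i,i,j,j$, then $\alpha^i+\alpha^j\geq2\pi$, so $i$ and $j$ are wide and all four points have order two. Thus separating spheres are covered by the first paragraph.

It remains to exclude a nonseparating sphere with $\delta(F)\leq4\pi$. Choose one with the fewest cone points. By the first paragraph, it is a hyperbolic 2-orbifold.

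We claim that its orbifold group $G$ injects into $\Gamma$. If not, the equivariant loop theorem \cite[Chapter 3]{BMP} gives a compressing disk $D_0$ with at most one cone point. Its boundary divides $F$ into disks $D_1,D_2$ with at least two cone points each. The spheres $D_0\cup D_1$ and $D_0\cup D_2$ have fewer cone points than $F$, and one of them is nonseparating. By minimality they cannot both have $\delta\leq\delta(F)$. So, say, $\delta(D_1)<\delta(D_0)<2\pi$. Then $D_0\cup D_1$ has exactly three cone points. It is therefore nonseparating, and it has $\delta<4\pi$. This contradicts minimality.

We now minimize energy among $G$-equivariant maps $u:\hyp^2\to Y(C_0)$, varying also the hyperbolic structure of the orbifold $F$. Minimizers exist for each structure \cite{GS}. Elements of $G$ of infinite order have translation lengths bounded below, so the collar argument of Schoen and Yau \cite{SY} keeps a minimizing sequence in a compact part of moduli space. We obtain a nonconstant weakly conformal harmonic map $u$. By Mese's theorem \cite{Mese}, its conformal factor $\lambda$ satisfies $\Delta\log\lambda\geq2\lambda$ weakly.

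Let $p\in\hyp^2$ lie over a cone point of label $j$, and let $\kappa$ be the order of $u$ at $p$. The link of $u(p)$ is the suspension of a circle of length $n_j\alpha^j$. A tangent map at $p$ \cite[\S3]{GS} is harmonic, conformal, equivariant and homogeneous of degree $\kappa$. So it is the cone over a closed geodesic of length $2\pi\kappa$ in this link.

An arc of this geodesic of length $2\pi\kappa/n_j$ joins a point to its image under the rotation by $\pm\alpha^j$. If the geodesic is the equator, this length is at least $\alpha^j$. If not, the latitude along it has least period $2\pi$, and the length is at least $2\pi$. In both cases $2\pi\kappa/n_j\geq\alpha^j$.

Since $\lambda=O(|\zeta|^{2\kappa-2})$ in a conformal coordinate $\zeta$ at $p$, the curvature measure $-\frac12\Delta\log\lambda$ has an atom of mass at most $-2\pi(\kappa-1)$ there. It is negative elsewhere. Gauss-Bonnet gives
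\[
2\pi\Bigl(2-\sum\bigl(1-\tfrac1{n_j}\bigr)\Bigr)
<-\sum\frac{2\pi(\kappa-1)}{n_j}
\leq-\sum\Bigl(\alpha^j-\frac{2\pi}{n_j}\Bigr),
\]
where the sums run over the cone points of $F$. This says that $\delta(F)>4\pi$, a contradiction.
\end{proof}

\section{Margulis Lemma}

In this section, we show that short loops at a point generate a virtually cyclic group, uniformly over $\mathcal C$. No lower bound on the local volume is assumed.

\subsection{Brief Outline}

For $y\in Y(C)$, let $\Gamma_\varepsilon(y)$ be the subgroup generated by the elements which move $y$ by less than $\varepsilon$.

\begin{PropNum}\label{Margulis}
There is $\varepsilon>0$ such that $\Gamma_\varepsilon(y)$ is virtually cyclic for all $C\in\mathcal C$ and all $y\in Y(C)$.
\end{PropNum}

We will find a small ball in $C$ whose boundary components all satisfy the hypothesis of Lemma~\ref{Spheres}. Here we use the opposite curvature bound: since its angles are $<2\pi$, the space $C$ has curvature $\geq-1$ in the sense of Alexandrov \cite{BGP}.

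\subsection{Distance Spheres}

Let $x\in C$ be nonsingular. Call a point of an open singular edge {\it $\eta$-oblique} if some shortest path from it to $x$ makes an angle $>\eta$ with both directions of the edge.

\begin{LemNum}\label{Radial}
Given $\eta>0$, $K>1$ and $0<r_1\leq1$, there is $r_0>0$ with the following property. For all $C$ and $x$, there is an interval $[r,Kr]\subset[r_0,r_1]$ such that no $\eta$-oblique point has its distance from $x$ in this interval.
\end{LemNum}

\begin{proof}
The link of a point on an edge is the suspension of a circle of length at most $4\pi/3$. In it, only the poles are at distance $\pi$. So a direction which is $\eta$ away from both poles is within $\pi-\eta'$ of every direction, where $\eta'>0$ depends only on $\eta$.

Let $q$ be $\eta$-oblique with $d(x,q)=a$, and let $q'$ be any point with $d(x,q')=b\leq1$. Let $\vartheta$ be the angle at $x$ between shortest paths to $q$ and $q'$. As $a/b\to0$, the hinge comparisons at $q$ and at $x$ give
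\[
b\leq d(q,q')+a\cos\eta'+o(a),\qquad d(q,q')\leq b-a\cos\vartheta+o(a).
\]
Hence $\vartheta\geq\eta'/2$ once $b/a$ exceeds a constant $K'(\eta)$.

Only boundedly many directions at $x$ can be $\eta'/2$ apart. So among intervals $[r,Kr]$ separated from each other by factors $K'$, only boundedly many contain the distance of an $\eta$-oblique point.
\end{proof}

Shortest paths from $x$ have no singular point in their interiors. They fill out the Dirichlet polyhedron, a starshaped polyhedron in $\hyp^3$ whose boundary maps onto the cut locus. For all but finitely many $\varrho$, the set at distance $\varrho$ from $x$ is a closed orientable surface, transverse to the cells of the cut locus and missing the vertices. Let $U_\varrho$ be the set of directions at $x$ of the shortest paths of length $\varrho$, and let $A(\varrho)\leq4\pi$ be its area. The function $A$ is nonincreasing.

\begin{LemNum}\label{GaussBonnet}
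Let $F$ be a component of such a distance sphere of radius $\varrho$. If $F$ contains no $\eta$-oblique point, then
\[
\delta(F)\cos\eta\leq2\pi\chi(F)-A'(\varrho)\sinh\varrho\cosh\varrho .
\]
\end{LemNum}

\begin{proof}
After rescaling, $F$ is glued from pieces of $U_\varrho$ along their boundary arcs. A face of the polyhedron, in a plane at distance $h$ from $x$, contributes arcs of a circle of angular radius $\vartheta$, where $\cos\vartheta=\tanh h/\tanh\varrho$. The set $U_\varrho$ lies on the outer side of these arcs. An arc subtending the angle $\phi$ at the center of its circle therefore has total geodesic curvature $-\phi\cos\vartheta$. Put $k=\sum\phi\cos\vartheta$, summed over all arcs. Then
\[
A'=\sum\phi\,(\cos\vartheta)'=-\frac{k}{\sinh\varrho\cosh\varrho}.
\]
Let $\theta_p$ be the total angle of $F$ at a point $p$ where it meets an edge of the cut locus. By Gauss-Bonnet, $\sum_p(2\pi-\theta_p)\leq2\pi\chi(F)+k$.

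Let $\alpha_p\leq2\pi$ be the cone angle of the edge through $p$. All shortest paths from $x$ to $p$ make the same angle $\psi\in(0,\pi/2)$ with this edge. Their projections divide the normal circle into arcs of lengths $2\beta_1,\dots,2\beta_m$, with $\sum\beta_i=\alpha_p/2$. Each arc is bisected by a face.

A dihedral angle $\beta$, measured from the plane through the edge and $x$, cuts out on the sphere the angle
\[
\theta(\beta)=\int_0^\beta\frac{\cos\psi\ du}{\cos^2u+\cos^2\psi\,\sin^2u}.
\]
The integrand is at least $\cos\psi$, is symmetric about $\pi/2$, and increases on $[0,\pi/2]$. So $\theta$ is superadditive on $[0,\pi]$. As $\theta(\pi)=\pi$,
\[
\theta_p=2\sum\theta(\beta_i)\leq2\theta(\alpha_p/2)\leq2\pi-(2\pi-\alpha_p)\cos\psi .
\]
At singular points $\psi\leq\eta$, and the defects at time $t$ are at least the initial ones. The inequality follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Margulis}]
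The possible values of $\delta(F)$ form a discrete set. So we can fix $\eta>0$ such that the inequality $\delta(F)\cos\eta\leq2\pi\chi(F)+\eta$ forces $F$ to satisfy the hypothesis of Lemma~\ref{Spheres}. The total variation of $A$ is at most $4\pi$. So we can fix $K$ such that every interval $[r,Kr]\subset(0,1]$ contains a generic $\varrho$ with $-A'(\varrho)\sinh\varrho\cosh\varrho\leq\eta$. Finally fix $r_1$ such that, for a ball of radius $r_1$ in $\hyp^3$, the volume plus the boundary area is less than $\volume C_0$.

The two lemmas give a ball $\Omega$ about $x$, of radius between $r_0$ and $r_1$, such that Lemma~\ref{Spheres} applies to every component $F_i$ of $\partial\Omega$. These surfaces miss the vertices, so we may regard them as surfaces in $M$. Let $R_i$ be the side of $F_i$ away from $\Omega$. If every $R_i$ had a virtually cyclic group, Lemma~\ref{Isoperimetric} would give
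\[
\volume C\leq\volume\Omega+\tfrac12\area\partial\Omega<\volume C_0 .
\]
This is excluded by the definition of $\mathcal C$. So for some $i$, the side containing $\Omega$ has a virtually cyclic group. A conjugate of it contains $\Gamma_{r_0}(y)$, for any given $y$ over $x$. Nonsingular points are dense, so $\varepsilon=r_0/2$ works for all $y$.
\end{proof}

\section{Compactness}

In this section, we show that collisions of two strands are the only degenerations in $\mathcal C$.

\subsection{Brief Outline}

\begin{PropNum}\label{Compactness}
Every sequence in $\mathcal C$ has a subsequence which converges, in the sense of \ref{Definitions}, to a compact cone-manifold whose vertices have valence four. If the times tend to $1$, the limit has no vertices.
\end{PropNum}

Nothing is asserted here about the slopes. We first bound the diameter, and then find a standard model for every ball of a fixed radius.

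\subsection{Diameter}

\begin{LemNum}\label{Diameter}
The diameters of the members of $\mathcal C$ are bounded.
\end{LemNum}

\begin{proof}
Fix a finite generating set of $\Gamma$. Let $\Delta(C)$ be the infimum, over $y\in Y(C)$, of the largest displacement of $y$ by a generator. We first show that $\Delta$ is bounded.

If $\Delta(C_k)\to\infty$, the rescaled actions have as an ultralimit an action of $\Gamma$ on an $\real$-tree without a global fixed point \cite{Bestvina,Paulin}. Suppose that $g,h$ fix an arc. The arc is a limit of segments in $Y(C_k)$ of lengths $l_k\to\infty$, whose ends are moved $o(l_k)$ by $g$ and $h$. By the $\CAT(-1)$ inequality, $g$ and $h$ act on the middle halves of these segments as translations, up to errors tending to zero.

So $[g,h]$ and $[g^2,h]$ move the midpoints by less than $\varepsilon$ for large $k$. By Proposition~\ref{Margulis} they generate a virtually cyclic group, and hence $g,h$ are not a free basis. By the Tits alternative for hyperbolic groups, all arc stabilizers are virtually cyclic. A hyperbolic group with such an action splits over a virtually cyclic subgroup \cite[Theorem 9.5]{BF}. This contradicts Lemma~\ref{NoSplitting}.

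Now fix an invariant triangulation of $Y(C_0)$, and choose $y\in Y(C)$ almost realizing $\Delta(C)$. For one vertex of the triangulation in each orbit, take the orbit of $y$ under its finite stabilizer, and send the vertex to the circumcenter of that orbit. Extend equivariantly, by geodesic coning, to a map $Y(C_0)\to Y(C)$. The images of simplices have diameters bounded in terms of $\Delta(C)$.

This map is equivariantly homotopic, along geodesics, to the lift of the map $M\to C$ which collapses the tangles. So it induces a map $M\to C$ of degree $\pm1$, which must be onto.
\end{proof}

By the Bishop-Gromov inequality, the volume of an $r$-ball in a member of $\mathcal C$ is now bounded below in terms of $r$. Likewise the number of disjoint $r$-balls is bounded above.

\subsection{Thin Parts}

Let $E\subset\Gamma$ be a maximal infinite virtually cyclic subgroup. It preserves a unique vertex or a unique axis in $Y$, which we call its {\it core} $\Lambda$. There are three types:
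\begin{enumerate}
\item[(a)] $\Lambda$ is a vertex, and $E\cong D_\infty$ is its stabilizer;
\item[(b)] $\Lambda$ is a line, and some element of $E$ reverses it;
\item[(c)] $\Lambda$ is a line, and $E$ preserves its orientation.
\end{enumerate}
In type (b), $E$ acts faithfully on $\Lambda$, because the nontrivial elements of a finite subgroup share their fixed set. So $E\cong D_\infty$ there too.

For $\mu\leq\varepsilon$, let $T_\mu(E)$ be the set of points moved less than $\mu$ by some element of $E$ of infinite order. Displacement functions are convex. So with each of its points, $T_\mu(E)$ contains the perpendicular from that point to $\Lambda$.

By Proposition~\ref{Margulis}, $\Gamma_\varepsilon(y)\subset E$ for $y\in T_\varepsilon(E)$. In particular, the stabilizers of these points lie in $E$. Also the sets $T_\varepsilon(E)$ for different $E$ are disjoint, and $T_\varepsilon(E)/E$ embeds in $C$.

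\begin{LemNum}\label{NoShort}
There is $\mu\in(0,\varepsilon/2)$, independent of $C$, such that $T_\mu(E)$ is empty for all $E$ of type {\rm(c)}.
\end{LemNum}

\begin{proof}
Let $y\in T_\mu(E)$. The ball $\ball_{\varepsilon/4}(y)$ lies in $T_\varepsilon(E)$, so its singular points lie on $\Lambda$. Its volume is therefore bounded above. Each point of $\ball_{\varepsilon/8}(y)$ has at least $\varepsilon/(8\mu)$ translates in it. So the image of $\ball_{\varepsilon/8}(y)$ in $C$ has volume $O(\mu)$. This bounds $\mu$ from below.
\end{proof}

\begin{LemNum}\label{Models}
There is a constant $R$ with the following property. If $E$ has type {\rm(a)} or {\rm(b)} and $y\in T_{\varepsilon/2}(E)$, then the $\varepsilon/4$-ball about the image of $y$ in $C$ is isometric to a ball in a model space, centered within $R$ of the origin. The model is the cone over a link $S$, or a space $H(\alpha,\beta,\varphi,d)$ with $d\leq\varepsilon$. Moreover, uniformly over $\mathcal C$:
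\begin{enumerate}
\item the links $S$ lie in a compact family with four cone points;
\item $(\varphi,d)$ stays away from $(0,0)$ and $(\pi,0)$;
\item $(\alpha+\beta,d)$ stays away from $(2\pi,0)$, where $d=0$ for a cone.
\end{enumerate}
\end{LemNum}

\begin{proof}
We first identify a small neighborhood of $\Lambda$. In type (a), it is a cone. In type (b), $\Lambda\subset T_\varepsilon(E)$. So the singular points of $\Lambda$ are the fixed points of the involutions in $E$. They are equally spaced, at a distance $d\leq\varepsilon$, and they lie on edges of order two. At each of them, the involution exchanges the two directions of $\Lambda$, which are at distance $\geq\pi$ in the link. Hence $\Lambda$ is orthogonal to the edge. Thus, near $\Lambda$, the space $Y$ agrees with the $D_\infty$-cover of some $H(\alpha,\beta,\varphi,d)$. In either type, let $\widehat Y$ be the $D_\infty$-cover of the complete model. It is $\CAT(-1)$.

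A singular point of $T_\varepsilon(E)$ off $\Lambda$ is fixed by an involution of $E$. This involution then fixes the perpendicular from that point to $\Lambda$. So every perpendicular in $T_\varepsilon(E)$ either runs along a singular line or is nonsingular away from its foot. Normal coordinates about $\Lambda$ therefore give an equivariant, locally isometric open embedding $T_\varepsilon(E)\to\widehat Y$. Its domain contains $\ball_{\varepsilon/4}(y)$.

Place points $\varepsilon/2$ apart along the perpendicular from $y$ to $\Lambda$. The $\varepsilon/4$-balls about them lie in $T_\varepsilon(E)$. They have disjoint images in $C$, since $E$ preserves the distance to $\Lambda$. Their number is bounded, and so $d(y,\Lambda)\leq R'$ for a uniform $R'$. We take $R=R'+\varepsilon$.

The same bound holds in $\widehat Y$ for points moved less than $\varepsilon/2$ by an element $g$ of infinite order. Indeed, suppose that a perpendicular of length $R'+1$ in $\widehat Y$ consisted of such points. Follow the corresponding perpendicular in $Y$. As long as its point $y'$ satisfies $d(y',gy')\leq\varepsilon/2$, the segment $[y',gy']$ lies in $T_\varepsilon(E)$. It is then also a geodesic of $\widehat Y$, so the two displacements agree. Hence the whole perpendicular stays in $T_{\varepsilon/2}(E)$, a contradiction.

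Apply this to the product of two distinct involutions. At distance $R'+1$ from $\Lambda$, their fixed lines in $\widehat Y$ are at least $\varepsilon/4$ apart. In type (b), this is (2). In type (a), it says that the cone points of $Z(S,s)$ are uniformly separated. Then $S$ has embedded disjoint cone disks of a definite radius. Having curvature $\geq1$, it lies in a compact family, and (1) follows. Finally, the central $\varepsilon/4$-ball of the model embeds in $C$. Its volume would tend to zero if (3) failed.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Compactness}]
Let $\mu$ be as in Lemma~\ref{NoShort}, and suppose that $y$ lies in no $T_\mu(E)$. We claim that $\Gamma_{\mu/2}(y)$ is finite. If not, it lies in some $E$. Its generators, and their products in pairs, have finite order. But in $D_\infty$ the product of two distinct involutions has infinite order, and in type (c) the elements of finite order form a finite group. This proves the claim.

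For such $y$, the ball $\ball_{\mu/4}(y)$ contains no vertex and meets at most one singular line. The cone angles are bounded below. So the image of $y$ is the center of a ball of a definite radius which is isometric to a ball in $\hyp^3$, or in the model with one singular line. All other points are covered by Lemma~\ref{Models}.

Thus every ball of a fixed radius in a member of $\mathcal C$ belongs to a compact family of models. A bounded number of these balls covers each member. Pass to a subsequence for which the models and the transition isometries converge, and glue the limits. By (1)--(3) of Lemma~\ref{Models}, the only change of type in the limit is that $H(\alpha,\beta,\varphi,d)$ may become the cone over $W(\alpha,\beta,\varphi)$. By (3), no vertex occurs in the limit at time $1$.
\end{proof}

\section{Continuous Families}

In this section, we combine the local theory with compactness, and prove the results stated in the introduction.

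\subsection{Existence and Uniqueness}

\begin{ThNum}\label{Deformation}
Let $C_0$ be a compact orientable hyperbolic 3-cone-manifold, singular along a link, with a strict angle set. Then $C_0$ belongs to a continuous family $\{C_t\}_{0\leq t\leq1}$ of clasped cone-manifolds with strictly increasing volume. The last member $C_1$ has no vertices, has the topological type of $C_0$, and has cone angles $\leq\pi$.
\end{ThNum}

\begin{proof}
By Proposition~\ref{Local}, the family exists for a short time. By the same proposition, the volume increases along any continuous family. So all members of a family starting at $C_0$ lie in $\mathcal C$. A family defined on a closed interval extends further unless it has reached $1$. It remains to treat a family on $[0,t_*)$.

Take $t_k\to t_*$ such that $C_{t_k}$ converges to $C_*$, by Proposition~\ref{Compactness}. After passing to a subsequence, each vertex $v$ of $C_*$ is of one of three kinds.
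\begin{enumerate}
\item It is a limit of spaces $H(\alpha_k,\beta_k,\varphi_k,d_k)$. Give it the slope of the equator. Then $\ell=\pi$.
\item It is a limit of vertices with a constant slope. Give it this slope. Then $\ell\geq\pi$ by continuity.
\item It is a limit of vertices with pairwise distinct slopes $s_k$. Then $\ell(S_v,s_k)\to\infty$. Give it, provisionally, one of these slopes for which it is tight.
\end{enumerate}

Proposition~\ref{Local} gives a family through $C_*$ on a neighborhood $J$ of $t_*$. Shrink $J$ so that the links of the third kind stay 2-bilipschitz to those of $C_*$. By the remark after that proposition, the member at time $t_k$ is isometric to $C_{t_k}$ for large $k$.

Fix such a $k$ with $\ell(S_v,s_k)>2\pi$ at all vertices of the third kind, and replace the provisional slopes by $s_k$. The result is a continuous family of clasped cone-manifolds on all of $J$, and it passes through $C_{t_k}$ with the right slopes. Joining it to the given family at $t_k$, we reach $t_*$, and we pass it unless $t_*=1$.
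\end{proof}

We use Kojima's rigidity theorem in the following form. If all cone angles are $\leq\pi$, then every angle preserving homeomorphism between compact orientable hyperbolic cone-manifolds, singular along links, is isotopic to an isometry. The statement about the isotopy class is contained in the proof of \cite[Corollary 1]{Kojima}. There the Mostow-Prasad isometry of the complete structures, which lies in the given class, is carried back along a common path of angles.

\begin{PropNum}\label{Uniqueness}
Let $\{C_t\}$ and $\{C'_t\}$ be continuous families on $[t_0,1]$. Let $h$ be a label preserving homeomorphism between their resolutions. Then, for every $t$, there is an isometry $C_t\to C'_t$ which preserves labels and slopes and induces $h_*:\Pi(C_t)\to\Pi(C'_t)$ up to conjugation.
\end{PropNum}

\begin{proof}
Let $T$ be the set of $t$ for which such an isometry exists. It contains $1$ by Kojima's theorem. It is open by Proposition~\ref{Local}(1).

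To see that it is closed, let $t_k\in T$ tend to $t$. A subsequence of the isometries converges to an isometry $\psi:C_t\to C'_t$, which preserves labels. Near a vertex $v$ of $C_t$, the space $C_{t_k}$ has either a vertex of slope $s_v$ or two separate strands. In the second case, $s_v$ is the only slope which bounds a disk between the strands. The same holds near $\psi(v)$, so $\psi$ preserves slopes. On the exterior of the singular set, $\psi$ is homotopic to the isometries at the times $t_k$ for large $k$. Hence it induces $h_*$.
\end{proof}

\subsection{Proof of Theorem and Corollaries}

\begin{proof}[Proof of Theorem]
Let $h:(C,\varSigma)\to(C',\varSigma')$ be the given homeomorphism. By Kojima's theorem we may assume that some angle exceeds $\pi$.

Suppose first that the angle set is strict. Apply Theorem~\ref{Deformation} to $C$ and to $C'$. Proposition~\ref{Uniqueness} at $t=0$ then gives an isometry $C\to C'$ which induces $h_*$ on the groups of the link complements.

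In general, decrease slightly the angles different from $\pi$, and increase the angles equal to $\pi$ by a smaller amount. By \eqref{Angles}, the new angle set is strict. By \cite{HK}, both $C$ and $C'$ have small deformations with these angles, and the first case applies to them. As the perturbation tends to zero, a subsequence of the isometries converges to an isometry $C\to C'$ inducing $h_*$.

The link complements admit complete hyperbolic structures of finite volume \cite[Theorem 1.2.1]{Kojima}. So by Waldhausen's theorem \cite{Waldhausen}, this isometry is isotopic to $h$ on the link exterior. The isotopy extends over the tubes about $\varSigma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Knots}]
In each of these cases \eqref{Angles} holds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Volumes}]
For angles $\leq\pi$, the assertion follows from Kojima's deformation and rigidity theorems and Schl\"afli's formula. So let $\alpha'>\pi$. Decreasing $\alpha'$ slightly increases the volume, so we may assume that $\alpha'<4\pi/3$. Let $\{C'_t\}$ be the family of Theorem~\ref{Deformation} starting at $C'$.

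If $\alpha\leq\pi$, then $\volume C'<\volume C'_1\leq\volume C$. If $\alpha>\pi$, let $t_0>0$ be the time at which the angles of $C'_t$ equal $\alpha$. Reparameterize the family starting at $C$ over $[t_0,1]$. By Proposition~\ref{Uniqueness}, $C'_{t_0}$ is isometric to $C$. Hence $\volume C'<\volume C$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} W. Ballmann and M. Brin, {\it Diameter rigidity of spherical polyhedra}, Duke Math. J. {\bf 97} (1999), 235--259.

\bibitem{Bestvina} M. Bestvina, {\it Degenerations of the hyperbolic space}, Duke Math. J. {\bf 56} (1988), 143--161.

\bibitem{BF} M. Bestvina and M. Feighn, {\it Stable actions of groups on real trees}, Invent. Math. {\bf 121} (1995), 287--321.

\bibitem{BMP} M. Boileau, S. Maillot and J. Porti, {\it Three-dimensional orbifolds and their geometric structures}, Panoramas et Synth\`eses 15, Soc. Math. France, 2003.

\bibitem{Bridson} M. Bridson, {\it On the semisimplicity of polyhedral isometries}, Proc. Amer. Math. Soc. {\bf 127} (1999), 2143--2146.

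\bibitem{BH} M. Bridson and A. Haefliger, {\it Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BGP} Yu. Burago, M. Gromov and G. Perelman, {\it A. D. Alexandrov spaces with curvature bounded below}, Russian Math. Surveys {\bf 47} (1992), no. 2, 1--58.

\bibitem{CEG} R. Canary, D. Epstein and P. Green, {\it Notes on notes of Thurston}, London Math. Soc. Lecture Note Ser. 111, 1987, 3--92.

\bibitem{CHK} D. Cooper, C. Hodgson and S. Kerckhoff, {\it Three-dimensional orbifolds and cone-manifolds}, MSJ Memoirs 5, 2000.

\bibitem{CS} M. Culler and P. Shalen, {\it Varieties of group representations and splittings of 3-manifolds}, Ann. of Math. {\bf 117} (1983), 109--146.

\bibitem{Fujii} M. Fujii, {\it On strong convergence of hyperbolic 3-cone-manifolds whose singular sets have uniformly thick tubular neighborhoods}, J. Math. Kyoto Univ. {\bf 41} (2001), 421--428.

\bibitem{Gromov} M. Gromov, {\it Curvature, diameter and Betti numbers}, Comment. Math. Helv. {\bf 56} (1981), 179--195.

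\bibitem{GS} M. Gromov and R. Schoen, {\it Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES {\bf 76} (1992), 165--246.

\bibitem{HK} C. Hodgson and S. Kerckhoff, {\it Rigidity of hyperbolic cone-manifolds and hyperbolic Dehn surgery}, J. Differential Geom. {\bf 48} (1998), 1--59.

\bibitem{Kojima} S. Kojima, {\it Deformations of hyperbolic 3-cone-manifolds}, J. Differential Geom. {\bf 49} (1998), 469--516.

\bibitem{LT} F. Luo and G. Tian, {\it Liouville equation and spherical convex polytopes}, Proc. Amer. Math. Soc. {\bf 116} (1992), 1119--1129.

\bibitem{MM} R. Mazzeo and G. Montcouquiol, {\it Infinitesimal rigidity of cone-manifolds and the Stoker problem for hyperbolic and Euclidean polyhedra}, J. Differential Geom. {\bf 87} (2011), 525--576.

\bibitem{MWYY} Y. Meng, B. Wu, T. Yang and Y. Yang, {\it On the volume conjectures for Dehn-filled 3-manifolds along fundamental shadow link complements with big volume}, arXiv:2611.08517.

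\bibitem{Mese} C. Mese, {\it The curvature of minimal surfaces in singular spaces}, Comm. Anal. Geom. {\bf 9} (2001), 3--34.

\bibitem{MW} G. Montcouquiol and H. Weiss, {\it Complex twist flows on surface group representations and the local shape of the deformation space of hyperbolic cone-3-manifolds}, Geom. Topol. {\bf 17} (2013), 369--412.

\bibitem{PP} D. Panov and A. Petrunin, {\it Ramification conjecture and Hirzebruch's property of line arrangements}, Compos. Math. {\bf 152} (2016), 2443--2460.

\bibitem{Paulin} F. Paulin, {\it Topologie de Gromov \'equivariante, structures hyperboliques et arbres r\'eels}, Invent. Math. {\bf 94} (1988), 53--80.

\bibitem{Petrunin} A. Petrunin, {\it An upper bound for the curvature integral}, St. Petersburg Math. J. {\bf 20} (2009), 255--265.

\bibitem{SY} R. Schoen and S.-T. Yau, {\it Existence of incompressible minimal surfaces and the topology of three dimensional manifolds with non-negative scalar curvature}, Ann. of Math. {\bf 110} (1979), 127--142.

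\bibitem{Waldhausen} F. Waldhausen, {\it On irreducible 3-manifolds which are sufficiently large}, Ann. of Math. {\bf 87} (1968), 56--88.

\bibitem{Weiss05} H. Weiss, {\it Local rigidity of 3-dimensional cone-manifolds}, J. Differential Geom. {\bf 71} (2005), 437--506.

\bibitem{Weiss07} H. Weiss, {\it Global rigidity of 3-dimensional cone-manifolds}, J. Differential Geom. {\bf 76} (2007), 495--523.

\bibitem{Weiss13} H. Weiss, {\it The deformation theory of hyperbolic cone-3-manifolds with cone-angles less than $2\pi$}, Geom. Topol. {\bf 17} (2013), 329--367.

\bibitem{Yoshida} K. Yoshida, {\it Degeneration of 3-dimensional hyperbolic cone structures with decreasing cone angles}, arXiv:1909.06622.

\end{thebibliography}

\end{document}
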